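# Smoothable weighted projective threefolds: finiteness and DeVleming's conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over ℂ. Weighted projective spaces are well formed, and *smoothing* means ℚ-Gorenstein smoothing over a smooth curve. We write $V_d$ for a del Pezzo threefold of degree $d$ and $Y_g$ for a prime Fano threefold of genus $g$.

Cones over the Markov-type planes of Hacking–Prokhorov [HP] give five infinite families.

| weights | equation | smooth fibre |
|---|---|---|
| $(a^2,b^2,c^2,abc)$ | $a^2+b^2+c^2=3abc$ | $\mathbb P^3$ |
| $(a^2,b^2,2c^2,4abc)$ | $a^2+b^2+2c^2=4abc$ | $\mathbb P^3$ |
| $(a^2,b^2,2c^2,2abc)$ | $a^2+b^2+2c^2=4abc$ | quadric |
| $(a^2,b^2,5c^2,5abc)$ | $a^2+b^2+5c^2=5abc$ | $V_5$ |
| $(a^2,2b^2,3c^2,6abc)$ | $a^2+2b^2+3c^2=6abc$ | $V_6$ |

**Previous results.** DeVleming–Li–Torres [DLT] developed the cone construction and found two weighted projective degenerations of $V_3$.

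DeVleming [DeV, Conjecture 4.64] conjectured that the first two rows are the only weighted projective degenerations of $\mathbb P^3$. Chen–Lee [CL1] verified this for weights at most 800 and for some classes of spaces $\mathbb P(1,a,b,c)$.

In [CL2], Chen–Lee listed the numerical candidates with weight sum at most 5000 for $V_1,\dots,V_4$ and the $Y_g$. Their main theorem smooths six of them, to $V_1,V_2,Y_6,Y_{10},Y_{12}$. They asked:

- **(Q1)** Does every family of smooth Fano threefolds of Picard number one have a weighted projective degeneration?
- **(Q2)** Apart from $\mathbb P^3$, the quadric and $V_5$, does each family have only finitely many?

**New results.** We answer both questions, prove the conjecture, and add a family to the existence theorem.

**Theorem A.** *All but finitely many smoothable weighted projective threefolds belong to the table, with the indicated smooth fibre.* There is no hypothesis on the Picard number. In particular, (Q2) has a positive answer.

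**Theorem B.** *DeVleming's conjecture holds: a weighted projective threefold that smooths to $\mathbb P^3$ belongs to one of the first two rows.*

**Theorem C.** *No weighted projective threefold smooths to $V_4$.* Thus (Q1) has a negative answer.

**Theorem D.** *$\mathbb P(3,12,20,25)$ smooths to $Y_7$.* This case was left open in [CL2].

We also compute the Fano index of any smoothing from the weights (Proposition 2.1). This eliminates the candidates for $Y_5$ and $Y_9$ in [CL2], since for them the formula gives index 2. We do not list the finite set in Theorem A, and we do not decide the candidates $\mathbb P(6,45,170,289)$ and $\mathbb P(8,25,55,352)$.

The main new tool is Theorem 3.1. The toric boundary deforms to a K3 surface, and its affine monodromy forces a relation in the $(2,3,r)$ triangle group. The affine structure we use is that of Gross–Hacking–Keel [GHK] and Engel [E].

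## 2. The index and the numerical equations

Let $\mathcal X$ be a smoothing of $X=\mathbb P(w_0,\dots,w_3)$, with parameter $t$ and general fibre $Y$. We freely shrink the base and make finite base changes. Since $(\mathcal X,X)$ is plt, the sheaf of any ℚ-Cartier Weil divisor on $\mathcal X$ is Cohen–Macaulay [KM, 5.25]. It therefore restricts to a divisorial sheaf on $X$.

Throughout, $\{i,j,k,l\}=\{0,1,2,3\}$. Put
$$S=\sum w_i,\quad P=\prod w_i,\quad g_{ij}=\gcd(w_i,w_j),\quad \gamma_{ij}=\gcd(g_{ij},S),\quad d=\prod_{i<j}\gamma_{ij}.$$
The six $\gamma_{ij}$ are pairwise coprime, and $\gamma_{ij}\mid w_k+w_l$. We regard them as labels on the edges of a tetrahedron.

The transverse singularity along $C_{ij}=\{x_k=x_l=0\}$ is $\frac1{g_{ij}}(w_k,w_l)$, with index-one cover $A_{\gamma_{ij}-1}$. It is a T-singularity, so $g_{ij}\mid\gamma_{ij}^2$ [KSB, 3.10].

**Proposition 2.1.** *The Fano index of $Y$ is $\iota=S/d$. After base change there is a Weil divisor $H$ on $\mathcal X$ with $\iota H\sim-K_{\mathcal X}$ and $\mathcal O(H)|_X=\mathcal O_X(d)$.*

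*Proof.* Suppose $-K_Y$ is divisible by $n$. After base change, taking closures gives $H$ with $nH\sim-K_{\mathcal X}$, and $H$ restricts to $\mathcal O_X(S/n)$.

A general hypersurface section of $\mathcal X$ through a general point of $C_{ij}$ is a terminal threefold germ. On it, every ℚ-Cartier Weil divisor is linearly equivalent to a multiple of the canonical class [Ka, §5]. Hence $S/n$ is a multiple of $S$ modulo $g_{ij}$. So $d\mid S/n$, that is, $n\mid S/d$.

Conversely, put $\iota=S/d$. We adapt Schlessinger's depth argument [Sc]. Let $\mathfrak X^\circ$ be the index-one covering stack of $\mathcal X$ minus the four vertices of $X$. On its central fibre, $\mathcal O(d)$ is a line bundle whose $\iota$-th power is $\omega^{-1}$. Roots of a line bundle extend uniquely over nilpotent thickenings, so we obtain compatible roots $L_n$ modulo $t^{n+1}$.

Let $F_n$ be the push-forward of $L_n$ to $\mathcal X$. The first higher direct image of $L_0$ is the second local cohomology of $\mathcal O_X(d)$ at the vertices. It vanishes because the depth is 3. Thus the $F_n$ form a flat compatible system of coherent sheaves with $F_0=\mathcal O_X(d)$.

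By Grothendieck's existence theorem they algebraize over $\mathbb C[[t]]$ to a Cohen–Macaulay sheaf $F$ of rank one. We also get a map $F^{\otimes\iota}\to\omega^{[-1]}$ that is an isomorphism along the smooth locus of $X$. On the generic fibre, $F$ is invertible. The map has no zeros there, since a divisor of zeros would specialize to a surface in $X$. So $\iota$ divides $-K_Y$. ∎

Put
$$G_j=\prod_{i\ne j}\gamma_{ij},\qquad \Delta_j=d/G_j,\qquad r_j=w_j/G_j,\qquad y_j=w_j/d=r_j/\Delta_j.$$
Let $\delta=(H|_Y)^3$, a positive integer.

**Proposition 2.2.** *We have $r_j\mid G_j$, and*
$$\sum_j y_j=\iota,\tag{1}$$
$$\sum_{i<j}\frac{\gamma_{ij}\gamma_{kl}}{r_ir_j}=\frac{24}{\iota},\tag{2}$$
$$d=\delta\,r_0r_1r_2r_3.\tag{3}$$

*Proof.* Equation (1) says $S=\iota d$. Equation (3) follows from $\delta=d^3/P$ and $\prod G_j=d^2$. Since $w_j$ is coprime to $\Delta_j$, it gives $r_j\mid G_j$.

For (2) we extend the computation of [CL1] to T-singularities. For sufficiently divisible $n$, the residues of $\prod(1-z^{w_i})^{-1}$ show that the linear coefficient of $h^0(\mathcal O_X(n))$ is
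$$\frac{S^2+\sum_{i<j} w_iw_j}{12P}+\sum_{i<j}\frac1{w_iw_j}\sum_{1\ne\zeta\in\mu_{g_{ij}}}\frac1{(1-\zeta^{w_k})(1-\zeta^{w_l})}.$$
Write $\gamma=\gamma_{ij}$. The subgroup $\mu_\gamma$ contributes $(\gamma^2-1)/12$ to the inner sum. Any other coset $\zeta\mu_\gamma$ contributes
$$\frac{\gamma(1-(uv)^\gamma)}{(1-u^\gamma)(1-v^\gamma)(1-uv)},\qquad u=\zeta^{w_k},\ v=\zeta^{w_l}.$$
This is zero because $g_{ij}\mid\gamma^2$.

The linear coefficient of $\chi(-mK_Y)$ is $S^3/(12P)+2$. Comparing the two at $n=mS$ gives $\sum\gamma_{ij}^2S/(w_iw_j)=24$, which is (2). ∎

## 3. The obstruction at a vertex

**Theorem 3.1.** *Unless $r_j=6$ and $\iota$ is odd, there is an $i$ with $r_j\mid\gamma_{ij}$. Moreover,*
$$\gamma_{jk}\equiv\pm\gamma_{jl}\pmod{r_j},\tag{4}$$
*except possibly when $r_j=5$ and $5\mid r_i$.*

### 3.1. Lattices

Take $j=0$. Write $p$ for this vertex, $r=r_0$, and $\gamma_e=\gamma_{0e}$ for $e=1,2,3$.

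Let $v_1,v_2,v_3$ be the standard basis of $\mathbb Z^3$, and put $o=(w_1,w_2,w_3)/w_0$. The toric chart at $p$ has lattice $N=\mathbb Z^3+\mathbb Zo$. The sublattice $N'=\mathbb Z^3+\mathbb Zro$ has index $r$, and the sum of coordinates is integral on $N'$. Let $L\subset N'$ be the kernel of this sum.

The vectors $u_1=(v_2-v_3)/\gamma_1$, $u_2=(v_3-v_1)/\gamma_2$ and $u_3=(v_1-v_2)/\gamma_3$ are primitive in $L$. Since $[N':\mathbb Z^3]=\gamma_1\gamma_2\gamma_3$, we have
$$\sum\gamma_eu_e=0,\qquad |\det\nolimits_L(u_2,u_3)|=\gamma_1\ \text{ and cyclically}.\tag{5}$$

The sum of the coordinates of $o$ is $h\equiv\iota\Delta_0/r \pmod{\mathbb Z}$. Projection along $v_i$ identifies the lattice of the toric surface $D_i=\{x_i=0\}$ with
$$N_i=L+\mathbb Z(o-hv_i)\subset L_{\mathbb Q}.$$
Define $\chi_i:N_i\to\mathbb Z/r$ by $\chi_i(L)=0$ and $\chi_i(o-hv_i)=\Delta_0$. Since $\Delta_0$ is a unit modulo $r$, the kernel is $L$.

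For primitive $u\in L$, let $T_u(x)=x+\det(u,x)u$. Let $\Gamma\subset SL(L)$ be the normal subgroup generated by all $T_u^r$.

**Proposition 3.2.** *There are integers $k_1,k_2,k_3$ with*
$$T_{u_1}^{k_1}T_{u_2}^{k_2}T_{u_3}^{k_3}\in\Gamma\tag{6}$$
*such that, for $\{e,i,j\}=\{1,2,3\}$, the map $T_{u_e}^{k_e}$ carries one of $(N_i,\chi_i)$, $(N_j,\chi_j)$ onto the other.*

*Proof.* **Step 1: a K3 degeneration.** The toric boundary $D$ lifts to $\mathcal D\in|-K_{\mathcal X}|$ because $H^1(X,-K_X)=0$. After adding $t$ times a general section, the general fibre of $\mathcal D$ is a smooth K3 surface [Sh].

The threefold $\mathcal D$ is Cohen–Macaulay and regular in codimension one, and $K_{\mathcal D}\sim0$. Inversion of adjunction [Kw] shows that $(\mathcal X,X+\mathcal D)$ is log canonical, hence so is $(\mathcal D,D)$. Thus $\mathcal D$ is canonical.

After base change, take a semistable resolution and run the minimal model program over $\mathcal D$ [KM, Ch. 7]. This gives a crepant map $f:\mathcal K\to\mathcal D$, an isomorphism off $D$, where $\mathcal K$ is ℚ-factorial, terminal and Gorenstein, and $(\mathcal K,\mathcal K_0)$ is dlt.

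By [Ka, 5.1], $\mathcal K$ is factorial. The double curves of $\mathcal K_0$ are normal and are locally intersections of two Cartier divisors. So $\mathcal K$ is smooth along them and $\mathcal K_0$ has simple normal crossings there. Elsewhere the components have at worst Du Val points. We replace each component by its minimal resolution $V$. Its double curves form an anticanonical divisor $\partial V$.

The strict transform $\widetilde D_i$ of $D_i$ is crepant over the toric pair $D_i$, so its boundary is a cycle. As for type III Kulikov models, connectedness then shows that every $V$ is rational and every $\partial V$ is a cycle of rational curves.

Let $\Sigma$ be the cell complex whose vertices, edges and faces are the triple points, double curves and components. It is a connected closed surface of Euler characteristic $\chi(\mathcal O_{\mathcal K_0})=2$, hence a sphere.

Let $\Sigma_p$ be the subcomplex of strata contracted to $p$. Its complement is connected because $\mathcal K_0\setminus f^{-1}(p)$ is connected. Hence every component of $\Sigma_p$ is simply connected.

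**Step 2: transport.** At a triple point $x\in V\cap V'\cap V''$, let $N_x$ be the sum-zero sublattice of $\mathbb Ze_V\oplus\mathbb Ze_{V'}\oplus\mathbb Ze_{V''}$. Seen from $V$, it has the basis $\nu_{V\cap V'}=e_{V'}-e_V$, $\nu_{V\cap V''}=e_{V''}-e_V$.

If $B',B,B''$ are consecutive in $\partial V$, define transport along $B$ by
$$\nu_B\mapsto\nu_B,\qquad \nu_{B'}\mapsto-\nu_{B''}-(B^2)\nu_B.$$
The self-intersections of $B$ on its two components sum to $-2$, so both components define the same transport.

On a toric surface, transport is the identity of the cocharacter lattice. Blowing up a corner of $\partial V$ does not change it. An *interior blow-up*, at a smooth point of $\partial V$ lying on $B$, changes it by a transvection along $\nu_B$.

**Step 3: a parallel character.** Choose $H$ with support containing none of $D_1,D_2,D_3$. Since $\mathcal O_X(rd)$ is invertible at $p$, we can write $rH=\operatorname{div}\varphi$ near $p$. Put $a_V=\operatorname{ord}_V(\varphi|_{\mathcal D})$, and define $\chi:N_x\to\mathbb Z/r$ by $e_V\mapsto a_V$.

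Over a neighbourhood of $p$, the divisor of $(\varphi/t^{a_V})|_V$ is $\sum\chi(\nu_B)B$ plus $r$ times a Cartier divisor. Hence
$$\sum_B\chi(\nu_B)(B\cdot Z)\equiv0\pmod r$$
for every complete curve $Z\subset V$ over $p$. This persists after corner blow-ups.

Taking $Z=B$ shows that $\chi$ is parallel on $\Sigma_p$. Taking for $Z$ the total transform of the exceptional curve of an interior blow-up on a curve $B$ over $p$ gives $\chi(\nu_B)=0$.

Let $\Gamma_x$ be generated by the transvections of $N_x$ along primitive vectors killed by $\chi$. These groups preserve $\chi$ and are parallel on $\Sigma_p$. We have shown that *contracting interior blow-ups changes transport over $p$ only by elements of these groups.*

**Step 4: the components.** There are three kinds to consider.

(a) Suppose $V$ is contracted to $p$. After corner blow-ups, $V$ is an iterated interior blow-up of a toric pair [GHK, 1.3]. So transport around $\partial V$ lies in $\Gamma_x$. By Step 1, the same holds for every closed edge path in $\Sigma_p$.

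(b) Suppose $V=\widetilde D_i$. Corner blow-ups of $V$ extract all the boundary curves of a toric resolution of $D_i$. The resulting surface maps to that resolution by corner and interior blow-downs. So the lattices at both ends of the boundary chain over $p$ are identified with $N_i$, and transport along the chain is the identity modulo $\Gamma_x$.

Under this identification $\chi=\chi_i$. To see this, choose $m\in\mathbb Z^3$ with $m_i=0$ and $\sum m_ew_e\equiv d\pmod{w_0}$. Near $p$, the function $\varphi|_{D_i}$ equals $x^{rm}$ up to a unit and an $r$-th power. Finally, $\langle rm,o\rangle\equiv\Delta_0\pmod r$.

(c) At the generic point of $C_{0e}=D_i\cap D_j$, the threefold $\mathcal D$ has the form $uv=t^n$. So $\widetilde D_i$ and $\widetilde D_j$ are joined by a chain of $n-1$ surfaces ruled over $C_{0e}$. The boundary of each consists of two sections $E,E'$ and two vertical chains, one of which lies over $p$.

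Blow up a corner if that chain is empty. Then contract the fibre over $p$ onto its component meeting $E$. Each contraction is a corner or interior blow-down, and what remains is a boundary curve of square zero. So, modulo $\Gamma_x$, transport sends $\nu_E$ to $-\nu_{E'}$. It also induces the identity between the quotients by these vectors, each identified with $\mathbb Z$ using the other curve at the corner.

**Step 5: the relation.** Compose the simplified transports of (c) across the chain over $C_{0e}$. We get an isomorphism $N_i\to N_j$ carrying $\chi_i$ to $\chi_j$. It sends the ray generator $(v_j-v_i)/g_{0e}$ to $-(v_i-v_j)/g_{0e}$, so it fixes $u_e$. It is the identity on $L_{\mathbb Q}/\mathbb Qu_e$, since both quotient lattices are the cocharacter lattice of $C_{0e}$. It preserves $L=\ker\chi_i=\ker\chi_j$. It is therefore $T_{u_e}^{k_e}$ for an integer $k_e$.

A transvection of $N_i$ along a primitive vector $u\in\ker\chi_i$ acts on $L$ as $T_u^{\pm r}$. The chains in (b) and (c) form a closed path in $\Sigma_p$. Applying (a) to this path gives (6). ∎

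### 3.2. Proof of Theorem 3.1

Put $n_e=\gcd(r,\gamma_e)$, so that $r=n_1n_2n_3$. We make three observations.

**(i) $n_e\mid k_e$.** Modulo $n_1$, the group $\Gamma$ is trivial, $u_2$ and $u_3$ are proportional, and $u_1,u_2$ form a basis. Applying (6) to $u_2$ gives $n_1\mid k_1$. The other cases follow by cyclic permutation.

**(ii) If $r>4$, then $r$ does not divide all three $k_e$.** If $r\mid k_e$, then $T_{u_e}^{k_e}$ fixes $o-hv_i$ modulo $L$. Compatibility with the characters gives $h(v_i-v_j)\in L$, so $r\mid\iota\gamma_e$. If this held for all $e$, then $r$ would divide $\iota\le4$.

**(iii) If $r\ge6$ and $r\mid k_1$, the theorem holds.** The quotient $\Lambda=SL(L)/\pm\Gamma$ is the $(2,3,r)$ triangle group, acting on the Euclidean or hyperbolic plane. The element $T_u$ is a rotation through $2\pi/r$, and it generates the stabilizer of its centre $c_u$.

By (ii) and (6), $T_{u_2}^{k_2}$ and $T_{u_3}^{k_3}$ are mutually inverse nontrivial rotations. So $c_{u_2}=c_{u_3}$. An element of $SL(L)$ sending $u_2$ to $u_3$ then lies in $\pm\langle T_{u_2}\rangle\Gamma$, and hence $u_3\equiv\pm u_2\pmod r$. By (5), $r\mid\gamma_1$ and $\gamma_2\equiv\pm\gamma_3\pmod r$.

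*The case $r\ge7$.* By (iii) we may suppose that $r$ divides no $k_e$. By (i), $r$ is not a prime power, so $r\ge10$. The three centres are not all equal, since otherwise $r$ would divide every $\gamma_e$.

The three nontrivial rotations in (6) have product 1. So their centres form a hyperbolic triangle with angles $\pi\kappa_e/r$, where $0<\kappa_e<r$ and $\kappa_e\equiv\pm k_e\pmod r$.

The double of this triangle is a branched cover of $\mathbb H^2/\Lambda$. Its three vertices lie over the point of order $r$. Over the points of order 2 and 3, every local degree is 2 and 3 respectively. So the degree is $6n$ for some $n\ge1$, and comparing areas gives
$$r-\sum\kappa_e=n(r-6).$$
Since $r\ge10$ and $\sum\kappa_e\ge3$, we get $n=1$ and $\sum\kappa_e=6$. Then (i) gives $r\le\kappa_1\kappa_2\kappa_3\le8$, a contradiction.

*The case $r=6$ with $\iota$ even.* The congruence (4) is automatic. Suppose that $3\mid\gamma_1$ and $\gamma_1$ is odd. Since $3h\in\mathbb Z$, the groups $N_2/L$ and $N_3/L$ have the same element of order two, and $T_{u_1}^{k_1}$ fixes it. This element is not $u_1/2$, because $g_{01}$ is odd. Hence $k_1$ is even. Now (i) and (iii) give $6\mid\gamma_1$, a contradiction.

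*The case $r\le5$.* Here $r$ is 1 or a prime power, so we may assume $r\mid\gamma_{01}$. The congruence (4) is automatic for $r\le4$. Let $r=5$ with $5\nmid r_1$, and put $\alpha=\gamma_{12}r_2$ and $\beta=\gamma_{13}r_3$. Equations (1) and (2) give
$$\gamma_{02}\alpha+\gamma_{03}\beta\equiv\gamma_{02}\beta+\gamma_{03}\alpha\equiv0\pmod5.$$
Hence $\gamma_{02}^2\equiv\gamma_{03}^2\pmod 5$. ∎

## 4. Proof of Theorem A

Draw an arrow $j\to i$ when $1<r_j\mid\gamma_{ij}$. If $i\rightleftarrows j$, then $r_ir_j\mid\gamma_{ij}$ by (3). Call a vertex a *leaf* if two of its edges have label 1. If $j\to i$, the vertex $j$ is not a leaf, and (4) holds, then $r_j\le\gamma_{jk}+\gamma_{jl}$.

Call $X$ a *cone* if some $\Delta_j=1$.

**Lemma 4.1.** *A smoothable cone belongs to the table, with the indicated smooth fibre.*

*Proof.* Let $\Delta_0=1$ and write $\gamma_{0i}=m_ir_i$. Then $w_i=m_ir_i^2$ for $i\ge1$, and $w_0=r_0d$. With $M=m_1m_2m_3$, equations (1)–(3) become
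$$\sum m_ir_i^2=(\iota-r_0)Mr_1r_2r_3,\qquad \frac{\sum m_i}{r_0}+(\iota-r_0)M=\frac{24}\iota,\qquad M=\delta r_0.$$
In particular $r_0<\iota$. Recall that $\delta=1$ if $\iota=4$, and $\delta=2$ if $\iota=3$. The solutions $(\iota,r_0;m)$ of the last two equations are
$$(4,1;1,1,1),\ (4,2;1,1,2),\ (3,1;1,1,2),\ (2,1;1,1,5),\ (2,1;1,2,3).$$
These are the five rows. ∎

Suppose there is an infinite sequence of distinct smoothable non-cones. Smooth Fano threefolds are bounded. So we may pass to a subsequence on which $\iota$ and $\delta$ are constant and each $r_j$ is either constant or tends to infinity. In the second case call $j$ *large*. By (3) some vertex is large.

By Theorem 3.1 each large vertex has an arrow, which we may take to be fixed. By (3), each label is a bounded multiple of the product of the large $r_j$ whose arrows lie on that edge. We make bounded integers constant by passing to further subsequences. We write $A\ll B$ when $A/B$ is bounded, and $A\asymp B$ when also $B\ll A$.

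**Case 1: no large vertex is a leaf.** By (4), each large $j$ receives an arrow from a large $i$, on an edge other than that of its own arrow, with $r_j\ll r_i$. So there is a directed cycle of length 3 or 4 whose $r_j$ are comparable. For length 4, every $y_j$ tends to zero, contradicting (1).

So let the cycle be $0\to1\to2\to0$. Vertex 3 receives no large arrow, so it is not large. The quotients in (4) are bounded, hence constant. Thus $r_0,r_1,r_2$ are increasing affine functions of one parameter. Let $\rho_j$ be the zero of $r_j$.

Up to positive constants,
$$w_0=r_0^2r_2,\quad w_1=r_1^2r_0,\quad w_2=r_2^2r_1,\quad w_3=1,\quad d=r_0r_1r_2.$$
The equation $\sum w_j=\iota d$ holds infinitely often, so it is a polynomial identity. Evaluating at $\rho_0$ gives $r_1(\rho_0)<0$, so $\rho_0<\rho_1$. Cyclically, $\rho_0<\rho_1<\rho_2<\rho_0$, which is absurd.

**Case 2: there is a large leaf, say $1\to0$.** Put $c=\gamma_{01}$, $a=\gamma_{02}$, $b=\gamma_{03}$ and $h=\gamma_{23}$. Then $h=\Delta_0>1$, and (2) gives
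$$ch\le24r_2r_3,\qquad ch\le24r_0r_1.$$

By the first inequality, one of the vertices 2, 3 is large and points to 0, say $3\to0$. Then $r_3\le h+1$ by (4). So 2 is large, $2\to3$, and $h\asymp r_2$. By the second inequality, 0 is large and does not point to 1. Altogether,
$$r_1\asymp c\ll r_3\ll r_2\ll r_0.$$

*Suppose $0\to2$.* By (4), $r_0\mid c\pm b$, $r_2\mid a\pm1$ and $r_3\mid h\pm1$. So $r_0\asymp r_2\asymp r_3$, and the three quotients are constant. All four $r_j$ are then increasing affine functions of one parameter. Their zeros $\rho_j$ are distinct, because the $r_j$ are pairwise coprime.

Up to positive constants,
$$w_0=r_0^2r_1r_3,\quad w_1=r_1^2,\quad w_2=r_2^2r_0,\quad w_3=r_3^2r_2,\quad d=r_0r_1r_2r_3.$$
Evaluating $\sum w_j=\iota d$ at $\rho_3$, $\rho_0$ and $\rho_2$ in turn gives $\rho_3<\rho_0<\rho_2<\rho_1$. At $\rho_1$ the identity reads $w_2+w_3=0$ with both terms positive, a contradiction.

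*Suppose $0\to3$.* Then $a$ is bounded, so (4) at vertex 2 forces $a=1$. Also $kr_0=c+\epsilon$ and $k'r_3=h+\epsilon'$, with $\epsilon,\epsilon'=\pm1$ and $k,k'$ positive integers. Hence all $r_j$ are comparable and $k,k'$ are constant.

Write $c=mr_1$, $h=m'r_2$ and $b=er_0r_3$. The positive integer $\lambda=(w_1+w_2)/b$ is bounded, hence constant. By its definition and (1), infinitely many integer points $(c,h)$ lie on both conics
$$\frac{c^2}m+\frac{h^2}{m'}=\frac{\lambda e}{kk'}(c+\epsilon)(h+\epsilon'),\qquad \frac{c(c+\epsilon)}k+\frac{h(h+\epsilon')}{k'}+\lambda=\iota ch.$$

A line through infinitely many of these points would contain a real point with $c=-\epsilon$. The first conic has no such point. So the two conics coincide. Comparing the coefficients of $ch$, $c$ and $h$ gives $\iota k=\iota k'=1$. The second conic is then an ellipse, which has finitely many integer points. This contradiction proves Theorem A. ∎

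## 5. Proofs of Theorems B and C

Here $(\iota,\delta)=(4,1)$ or $(2,4)$. By Lemma 4.1 it suffices to exclude non-cones.

Since $\iota$ is even, every vertex with $r_j>1$ has an arrow. By (3), each label is the product of the $r_j$ whose arrows lie on that edge, except that one edge has an extra factor $\delta$.

Suppose every edge with label greater than 1 carries an arrow. A cycle of such edges must be directed, since each vertex has at most one arrow. If there is no cycle, these edges form a forest not contained in a star. Up to relabelling, there are five shapes:

- **(I)** two disjoint edges;
- **(II)** $0\to1\to2\to3\to0$;
- **(III)** $0\to1\to2\to0$, with $r_3\mid\gamma_{03}$ (possibly $r_3=1$);
- **(IV)** the path $2-0-1-3$, with $2\to0\to1$ and $r_1r_3\mid\gamma_{13}$;
- **(V)** the same path, with $2\to0\rightleftarrows1\leftarrow3$.

For the paths, put $a=\gamma_{02}$, $c=\gamma_{01}$ and $b=\gamma_{13}$. Equation (2) reads
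$$\frac c{r_0r_1}+\frac c{r_2r_3}+\frac{ab}{r_0r_2}+\frac{ab}{r_1r_3}+\frac1{r_0r_3}+\frac1{r_1r_2}=\frac{24}\iota.\tag{7}$$

In shape (III), suppose $\gamma_{03}=r_3$, and write $\gamma_{01}=e_0r_0$, $\gamma_{12}=e_1r_1$, $\gamma_{02}=e_2r_2$. Then
$$(y_0,\dots,y_3)=\Big(\frac{r_0}{e_1r_1},\frac{r_1}{e_2r_2r_3},\frac{r_2}{e_0r_0r_3},\frac{r_3}{\delta r_0r_1r_2}\Big),$$
$$\frac{e_1r_1+e_2}{r_0}+\frac{e_0r_3+e_2r_2}{r_1r_3}+\frac{e_0r_0}{r_2r_3}+\frac{e_1r_3}{r_2}=\frac{24}\iota.\tag{8}$$
The $r_j$ are pairwise coprime here. So (8) and (4) give
$$s:=\frac{e_1r_1+e_2}{r_0}\in\mathbb Z,\quad r_1\mid e_0r_3+e_2r_2,\quad r_1\mid e_0r_0\pm1,\quad r_2\mid e_1r_1\pm1.\tag{9}$$

### 5.1. Proof of Theorem B

Now $\delta=1$, $\sum y_j=4$, and the right side of (2) is 6. Every label greater than 1 carries an arrow.

**(I)** Both labels occur as terms of (2), so they are 2 and 3. The weights are then $(2,4,3,9)$, and $S\ne4d$.

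**(II)** By (4), $r_0\le r_3+1\le r_2+2<r_1r_2$. So $y_0<1$, and likewise every $y_j<1$.

**(III)** We have $r_0\mid r_1+1$ and $r_1\le r_0+1$. The case $(r_0,r_1)=(2,3)$ leaves no value for $r_2$, so $r_0=r_1+1$. Then $r_2$ is odd and divides $r_1-1$, so $r_1\ge4$. By (8) and (9),
$$y_0\le\tfrac54,\qquad y_1\le\tfrac1{r_2}+\tfrac1{r_3}\le\tfrac43,\qquad y_2<1,\qquad y_3<\tfrac6{20}.$$
The sum is less than 4.

**(IV)** Here $a=r_2$, $c=r_0$ and $b=r_1r_3$. We have $a+b/c<6$ by (7), and $c\mid a\pm1$ by (4). Also $b\mid w_0+w_2$ gives $b\mid a+c^2$. This leaves $(a,b,c)=(2,11,3)$, $(5,2,3)$ or $(5,3,4)$. Now
$$\sum y_j=\frac{a+c^2}{bc}+\frac{cr_1+r_3}{ac}.$$
This is $8/3$ or 6 in the first case, and less than 4 in the other two.

**(V)** Here $a=r_2$, $b=r_3$ and $c=r_0r_1$. Equations (1) and (7) become
$$a^2+b^2=\lambda c,\quad\text{where }\lambda=4ab-ar_0-br_1,$$
$$c^2+ar_1(b^2+1)+br_0(a^2+1)=5abc.$$

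Reducing modulo $c$ shows that $a^2\equiv1\pmod{r_0}$ if and only if $b^2\equiv1\pmod{r_1}$. If $r_0=r_1=5$, one of these holds because $5\mid a^2+b^2$. So the exception in Theorem 3.1 does not occur, and $r_0\mid a\pm1$, $r_1\mid b\pm1$.

Put $n=ab-c$. The two equations combine to
$$ab(\lambda-3n)=n^2+ar_1+br_0.\tag{10}$$
Since $c$ divides both $(a^2-1)(b^2-1)$ and $a^2+b^2$, it divides $a^2b^2+1$, hence also $n^2+1$. As $c$ is composite, this forces $c\ge10$ and $|n|\ge3$.

If $n<0$, then $|n|\le a+b+1\le ab$. The right side of (10) is less than $ab(|n|+3)$, while the left side is at least $ab(3|n|+1)$. This is impossible.

If $n>0$, then $\lambda\ge3n+1$ by (10). We have $b/r_0+a/r_1<5$ by (7), and also $r_0\le3a/2$ and $r_1\le3b/2$. Therefore
$$3n+1\le\lambda=\frac{ab}c\Big(\frac ab+\frac ba\Big)<\frac{15}2\Big(1+\frac n{10}\Big).$$
This gives $n<3$, a contradiction. ∎

### 5.2. Proof of Theorem C

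Now $\delta=4$, $\sum y_j=2$, and the right side of (2) is 12. Exactly one label $\gamma_{ij}$ is even.

**Lemma 5.1.** *One of $r_i,r_j$ is even, so $8\mid\gamma_{ij}\mid w_k+w_l$. If $X$ is not a cone, neither $i$ nor $j$ is a leaf.*

*Proof.* Take $ij=01$. Put $A=\gamma_{01}\gamma_{23}$, $B=\gamma_{02}\gamma_{13}$, $C=\gamma_{03}\gamma_{12}$ and $\sigma=w_2+w_3$. Equation (2) becomes
$$A(r_0r_1+r_2r_3)+r_0(Br_2+Cr_3)+r_1(Br_3+Cr_2)=12r_0r_1r_2r_3.$$
We have $4\mid\sigma$, and odd squares are 1 modulo 8. So the last two brackets are congruent to $\sigma$ modulo 8. If $r_0,r_1$ were both odd, the equation would read $0\equiv4\pmod8$.

Suppose 0 is a leaf and $r_1$ is odd. Then $r_0$ is even, $Br_3+Cr_2=\sigma/\gamma_{23}$, and $\sigma/\gamma_{01}=(2d-w_0-w_1)/\gamma_{01}$ is odd. Dividing the equation by $r_0$ gives $4+0+4\equiv4\pmod8$, which is false.

If 0 is a leaf and $r_1$ is even, then $\gamma_{01}=4r_0r_1$. So (2) gives $4\gamma_{23}<12$. Hence $\gamma_{23}=1$ and $X$ is a cone. ∎

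Thus the five shapes apply, and the even edge has no leaf end. This excludes (I). In (V), the lemma would give $8\mid r_2^2+r_3^2$, which is impossible.

**(IV)** Here $a=r_2$, $c=4r_0$ with $r_0$ even, and $b=r_1r_3$. The lemma gives $r_1\equiv7\pmod8$, and $b\mid w_0+w_2$ gives $b\mid4r_0^2+a$. Equation (7) is
$$\frac{4a+1}{ar_1}+\frac{4r_0^2+a}{ar_0r_3}+\frac b{r_0}+a=12.$$
So $r_1\mid4a+1$ with $a\le11$ odd. This leaves $(a,r_1)=(11,15)$ or $(5,7)$.

Recall that $r_0\mid a\pm1$. In the first case $b/r_0>1$, so the left side exceeds 12. In the second, $7\mid4r_0^2+5$ forces $r_0=2$, and then $r_3\in\{1,3\}$. The left side is $56/5$ or $84/5$.

**(II)** Say $\gamma_{01}=4r_0$. The other $r_j$ are odd and at least 3. By (4),
$$2r_3\le r_2+1,\qquad 2r_2\le r_1+1,\qquad r_1\le4r_0+1,\qquad r_0\le r_3+1.$$
So $y_1\le(4r_3+5)/(r_3(2r_3-1))\le17/15$, and each other $y_j$ is less than $1/4$. The sum is less than 2.

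**(III), $e_2=4$.** The lemma gives $r_0\equiv7\pmod8$. By (9), $r_0\mid r_1+4$ and $2r_1\le r_0+1$. So $(r_0,r_1)=(7,3)$, and $y_0>2$.

**(III), $e_0=4$.** Here $r_0$ is even, $r_1\equiv7\pmod8$ and $sr_0=r_1+1$. By (9), $s\equiv\pm4\pmod{r_1}$. Since $s$ divides $(r_1+1)/2$, this forces $s=4$.

We also have $3\le r_2\le2r_0$ and $y_1\le4/r_2+1/r_3$. Since $y_1<2$, the two middle terms of (8) sum to less than $8/7+16/7$. So $4<r_3/r_2<8$, and $r_3\ge13$. Hence
$$\sum y_j\le\tfrac27+\big(\tfrac43+\tfrac1{13}\big)+\tfrac1{26}+\tfrac17<2.$$

**(III), $e_1=4$.** Here $r_1$ is even, $sr_0=4r_1+1$, and $s\equiv r_0\equiv\pm1\pmod{r_1}$. If $s>1$, then $(r_1-1)^2\le4r_1+1$, which gives $s=r_0\in\{3,5\}$. So in all cases $4r_1+1$ is $r_0$ or $r_0^2$.

By coprimality, $r_2\mid4r_1-1$. Also $\gamma_{12}\mid w_0+w_3$ gives $4r_1\mid r_2+r_3$.

If $r_3=1$, then $r_2=4r_1-1$, and the left side of (8) is at most $5+4+13/7<12$. If $r_3>1$, then $r_3>r_2$, while (8) gives $r_3<3r_2$. Hence
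$$\sum y_j\le\tfrac98+\tfrac16+\tfrac13+\tfrac18<2.\qquad∎$$

## 6. Proof of Theorem D

We first deform $X=\mathbb P(3,12,20,25)$ to a threefold whose only singularities are a curve of $A_2$ points. The equations are modelled on rank-two cluster recurrences.

**The family.** The 20th Veronese ring $A_0$ of $X$ is normal and Gorenstein. It is generated by
$$z=x_2,\quad R=x_0x_1x_3,\quad W=x_0^5x_3,\quad f_k=x_0^{4k}x_1^{5-k}\ (0\le k\le5),\quad s=x_3^4,$$
of degrees $1,2,2,3,5$ respectively.

In the field $\mathbb C(\tau,z,R,f_0,f_1)$, put $q=\tau^2(R+z^2)$ and deform the other generators by
$$sf_1=R^4+\tau(R+z^2)f_0^2,\qquad Wf_0=Rf_1+\tau s,$$
$$Wf_k=Rf_{k+1}+qf_{k-1}\quad(1\le k\le4).\tag{11}$$
Then $f_0f_2-f_1^2=\tau R^3$. Put $(U_1,\dots,U_4)=(1,\ W,\ W^2-Rq,\ W^3-2RqW)$. Induction using (11) gives
$$f_if_{j+1}-f_{i+1}f_j=\tau R^{4-j}q^iU_{j-i}\quad(0\le i<j\le4),\tag{12}$$
$$sf_k=WR^{5-k}U_{k-1}+\tau(R+z^2)f_1f_{k-2}\quad(2\le k\le5).$$

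Let $\mathcal A$ be the graded $\mathbb C[\tau]$-algebra generated by these elements. It is a domain, hence flat. Modulo $\tau$, the relations above say
$$\operatorname{rank}\begin{pmatrix}R&f_0&\cdots&f_4\\W&f_1&\cdots&f_5\end{pmatrix}\le1,\qquad sf_k=R^{5-k}W^{k-1}\quad(1\le k\le5).$$
Their solutions are $(R,W)=\alpha(u,v)$, $f_k=\beta u^{5-k}v^k$, with $\beta vs=\alpha^4$. This set is irreducible of dimension four, so it is $\operatorname{Spec}A_0$.

The central fibre is reduced where $f_0f_1\ne0$. By Hironaka's lemma [Ha, III.9.12], $\mathcal A/\tau=A_0$. Thus $\mathcal A$ is Gorenstein near $\tau=0$, and $\operatorname{Proj}\mathcal A$ is a ℚ-Gorenstein deformation of $X$ with $-K=\mathcal O(3)$. Let $Z$ be a general fibre. On $Z$ the generator $s$ is redundant.

**Singularities of $Z$.** The affine cone over $Z$ is smooth off its vertex:

- Where $R\ne0$, it is the hypersurface $Rf_1^2-Wf_0f_1+qf_0^2+\tau R^4=0$. Euler's identity in $f_0,f_1$ shows that this is smooth. The same argument with $f_4,f_5$ applies where $q\ne0$.
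- Where $R=q=0$ and $W\ne0$, we have $f_0f_5=\tau W^3\ne0$. The four equations (11) and the case $(i,j)=(0,4)$ of (12) have independent differentials.
- Where $R=W=z=0$, the $f_k$ lie on the cone over a rational normal quintic $C$. If $f_0\ne0$, then (12) eliminates $f_2,\dots,f_5$, and the first equation of (11) has nonzero linear part in $R,W$. The case $f_5\ne0$ is similar, using the last equation of (11).

By (12), only the vertex has $z=f_0=\dots=f_5=0$. So the only nontrivial stabilizer is $\mu_3$ along $C$, with transverse weights $(1,2)$. Hence $Z$ is smooth off $C\cong\mathbb P^1$ and is locally $A_2\times\mathbb A^1$ along $C$. Also $-K_Z\cdot C=5$.

**Picard number of $Z$.** Inverting $f_0f_1$ in the coordinate ring of the cone gives $\mathbb C[z,R,f_0^{\pm1},f_1^{\pm1}]$. On the hypersurface chart $R\neq0$, the divisors $f_0=0$ and $f_1=0$ are reduced and irreducible.

On $\{R=f_0f_1=0\}$, equations (11) and (12) give
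$$f_1=f_2=f_3=qf_0=0,\qquad f_4^2=-\tau q^3,\qquad f_0f_5=\tau W^3.$$
This locus has dimension at most two. So $f_0$ and $f_1$ are prime, and the cone is factorial by Nagata's criterion. Since $H^1(\mathcal O_Z)=H^2(\mathcal O_Z)=0$, we get $b_2(Z)=1$.

**Smoothing $Z$.** We use the local-to-global and vanishing-cycle methods of [DLT] and [CL2].

The determinant of the orbifold normal bundle of $C$ has degree $5-2=3$. The local equation is $uv=\zeta^3$, and its deformation coefficients of $1$ and $\zeta$ are sections of the cube and the square of this determinant. So $\mathcal T^1_Z$ is an extension of $\mathcal O_C(9)$ by $\mathcal O_C(6)$. Hence $H^1(\mathcal T^1_Z)=0$, and $H^0(\mathcal T^1_Z)\to H^0(\mathcal O_C(9))$ is surjective.

Akizuki–Nakano vanishing for orbifolds gives $H^2(T_Z)=H^2(\Omega^{[2]}_Z(-K_Z))=0$. Since $Z$ has hypersurface singularities, its deformations are unobstructed. We may therefore choose one whose first-order term is a section $\sigma\in H^0(\mathcal O_C(9))$ with simple zeros.

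In local analytic coordinates this family is $uv=\zeta^3+t\cdot(\text{unit})$ where $\sigma\ne0$, and $uv=\zeta^3+tx$ at a zero of $\sigma$. So the general fibre $Y$ is a smooth Fano threefold, with
$$(-K_Y)^3=\frac{60^3}{3\cdot12\cdot20\cdot25}=12.$$

The vanishing cohomology is concentrated in degree two. It is a local system on $C\setminus\{\sigma=0\}$, and it has zero stalks at the zeros of $\sigma$, where the Milnor fibre is contractible. It therefore has no global sections, so $H^2(Z,\mathbb Q)\to H^2(Y,\mathbb Q)$ is surjective. Thus $\rho(Y)=1$, and $Y$ is a prime Fano threefold of genus 7.

In the algebraic stack of ℚ-Gorenstein families [AH], the closure of the locus of smooth $Y_7$ contains the general $Z$. It therefore contains $X$. A curve through $X$ meeting that locus gives the required smoothing. ∎
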